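\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ok}{\mathcal{O}}
\newcommand{\OB}{\mathfrak{O}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{def1}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\begin{document}
\title[Washington's conjecture on class numbers]{A counterexample to Washington's conjecture on class numbers in $\Z_p$-extensions}
\author{Claude}
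\date{Autonomous unpublished manuscript}

\subjclass[2020]{11R23, 11R29, 11G16}
\keywords{anticyclotomic $\Z_p$-extension, non-$p$-part of the class number, elliptic units, complex multiplication, equidistribution of CM points}

\begin{abstract}
Let $p$ and $\ell$ be distinct primes, and let $h_n$ be the class number of the $n$-th layer of a $\Z_p$-extension of a number field. Washington conjectured in 1975 that the $\ell$-adic valuation of $h_n$ has the form $\beta p^n+\nu$ for all large $n$. We show that this conjecture is false.

For every prime $p\ne 3$, we determine the growth of the $3$-class groups in the compositum of $\Q(\zeta_9)$ with the anticyclotomic $\Z_p$-extension of $\Q(\sqrt{-3})$. If $p\equiv 2\pmod 3$, then these groups eventually grow in every second layer and remain unchanged in the other layers. The sequence $v_3(h_n)/p^n$ has the two limit points $1/(p+1)$ and $p/(p+1)$.

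The proof combines an explicit congruence for the $3$-adic logarithms of elliptic units with the equidistribution of CM points.
\end{abstract}

\maketitle

\section{Introduction} \label{section:1}

Let $K_\infty/K$ be a $\Z_p$-extension of a number field, let $K_n$ be its layer of degree $p^n$, and let $h_n$ be the class number of $K_n$. A classical theorem of Iwasawa (see \cite{Iw59}) says that
\[ v_p(h_n)=\mu p^n+\lambda n+\nu \]
for all large $n$, with integers $\mu$, $\lambda$ and $\nu$ which do not depend on $n$.

Much less is known about the $\ell$-part of $h_n$ for a prime $\ell\ne p$. In this case the $\ell$-class group of $K_{n-1}$ is a direct summand of that of $K_n$, and no structure theory relates the complements for different $n$. Washington began the study of this problem in \cite{Wa75}. Adapting Iwasawa's construction of positive $\mu$-invariants (see \cite{Iw73}), he showed that $v_\ell(h_n)$ can grow at least as fast as $p^n$, and he proposed the following analogue of Iwasawa's formula.

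\begin{conjecture}[Washington] \label{conj}
Let $K_\infty/K$ be a $\Z_p$-extension of a number field, and let $\ell\neq p$ be a prime. Then there are constants $\beta\ge 0$ and $\nu$ such that
\[ v_\ell(h_n)=\beta p^n+\nu \]
for all sufficiently large $n$.
\end{conjecture}

Washington proved the conjecture, with $\beta=0$, for the cyclotomic $\Z_p$-extensions of abelian number fields (see \cite{Wa78}), and Sinnott found a second proof in \cite{Si87}. Boundedness results of the same kind are known over certain abelian extensions of imaginary quadratic fields in which the relevant primes split. They are due to Lamplugh for split prime $\Z_p$-extensions (see \cite{La15}) and to Kundu and Lei for anticyclotomic $\Z_p$-extensions (see \cite{KL}). The analogue of Conjecture~\ref{conj} for the number of spanning trees in a $\Z_p$-tower of graphs is a theorem of Lei and Valli\`eres (see \cite{LV}, and \cite{LM} for towers of digraphs). For number fields, the general conjecture has to our knowledge remained open.

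In this article we disprove it.

\begin{thm} \label{thm:A}
Let $p\equiv 2\pmod 3$ be a prime, let $K=\Q(\zeta_9)$, and let $K_\infty$ be the compositum of $K$ with the anticyclotomic $\Z_p$-extension of $\Q(\sqrt{-3})$. There is an integer $\nu$ such that the following holds for all sufficiently large $n$. If $p$ is odd, then
\[ v_3(h_n)=\nu+\begin{cases} (p^{n+1}-p)/(p+1) & \text{if $n$ is even},\\ (p^{n}-p)/(p+1) & \text{if $n$ is odd}.\end{cases} \]
If $p=2$, then
\[ v_3(h_n)=\nu+\begin{cases} (2^{n}-1)/3 & \text{if $n$ is even},\\ (2^{n+1}-1)/3 & \text{if $n$ is odd}.\end{cases} \]
In particular, $v_3(h_n)/p^n$ does not converge, and Conjecture~\ref{conj} is false.
\end{thm}

Thus the conjecture cannot be repaired by adding a term $\lambda n$, or any other term of size $o(p^n)$.

Theorem~\ref{thm:A} follows from a description of the class groups themselves, which holds for every $p\ne3$. Let $k=\Q(\sqrt{-3})$, let $k_n$ be the $n$-th layer of its anticyclotomic $\Z_p$-extension, and let $K_n=k_n(\zeta_9)$. For $n\ge1$, the conductor of $k_n/k$ is $p^m$, where
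\begin{equation} \label{eq:m}
m=m(n)=\begin{cases} n+1 & \text{if $p$ is odd},\\ n+2 & \text{if $p=2$}.\end{cases}
\end{equation}
We write $Y(F)$ for the $3$-primary part of the ideal class group of a number field $F$.

\begin{thm} \label{thm:B}
Let $p\ne 3$ be a prime. For all sufficiently large $n$, we have $Y(k_n)\cong Y(k_{n-1})$ and
\[ Y(K_n)\cong\begin{cases} Y(K_{n-1}) & \text{if } p^{m(n)}\equiv 1\pmod 3,\\ Y(K_{n-1})\oplus(\Z/3\Z)^{p^n-p^{n-1}} & \text{if } p^{m(n)}\equiv 2\pmod 3.\end{cases} \]
\end{thm}

Let us explain where the alternation comes from. The prime $\sqrt{-3}$ of $k$ splits completely in $k_n$, and the primes above it are the only ones which ramify in the cubic extension $K_n/k_n$. Each faithful character $\chi$ of $\Gal(k_n/k)$ therefore occurs once among the ramified primes and once among the units of $k_n$. Iwasawa's construction needs more ramified primes than units, so it gives nothing in this balanced situation. Kummer theory identifies the dual of the genus group of $K_n/k_n$ with a Selmer group whose coefficients are the $\sqrt{-3}$-torsion points of the Fermat cubic. If $p$ is inert in $k$, then the root number of the $\chi$-twist of the Hecke character of this curve alternates with the exponent of the conductor of $\chi$, as Greenberg observed in \cite{Gr83}. This suggests that the Selmer group, and with it the class group, is forced to grow in every second layer.

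Our proof does not use root numbers or parity theorems. We compute the $3$-adic logarithms of elliptic units modulo $27$, in terms of the quaternion which is the reduction of the corresponding isogeny (see Proposition~\ref{prop:congruence} and Lemma~\ref{lemma:Phi}). This is the main new step. It uses the crystalline periods of canonical liftings, in the spirit of Gross and Hopkins (see \cite{Gro86, GH}). The logarithm has two coordinates. The first one is constant modulo $27$ on the elliptic units of conductor $p^m$ if $p^m\equiv 2\pmod 3$, and this produces the ideal classes. In all other cases we need to know that certain character sums do not vanish modulo $3$. Here we follow Vatsal (see \cite{Va03}), combining the trace argument of Washington and Sinnott with the theorem of Cornut and Vatsal on CM points (see \cite{CV}), which rests on the work of Ratner. Burungale, He, Kobayashi and Ota have used definite quaternion algebras in a related way to study central Hecke $L$-values modulo $\ell$ (see \cite{BHKO}).

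The article is structured as follows. We fix our notation in Section~\ref{section:2} and introduce the relevant elliptic curve in Section~\ref{section:3}. In Section~\ref{section:4} we derive the class number formula that we need. The congruence for elliptic units is proved in Section~\ref{section:5}, and the non-vanishing results are proved in Section~\ref{section:6}. Section~\ref{section:7} contains the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Background and notation} \label{section:2}

\subsection{General notation}
Throughout, $p\neq 3$ is a prime. We fix embeddings of $\overline{\Q}$ into $\C$ and into $\overline{\Q}_3$. Let
\[ \pi=\sqrt{-3},\qquad \zeta=(-1+\pi)/2,\qquad k=\Q(\pi),\qquad \Ok=\Z[\zeta],\qquad \Ok_p=\Ok\otimes\Z_p. \]
For a number field $F$, we denote by $Y'(F)$ the quotient of $Y(F)$ by the $3$-primary part of the subgroup generated by the primes above $3$.

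Let $k_\pi=\Q_3(\pi)$, with ring of integers $\Ok_\pi=\Z_3\oplus\Z_3\pi$. We write each $x\in k_\pi$ as
\[ x=x^++x^-\pi,\qquad x^\pm\in\Q_3, \]
and we use the same notation for elements of $\Ok_\pi/3\Ok_\pi=\F_3\oplus\F_3\pi$. Let $L=k_\pi(i)$ be the unramified quadratic extension of $k_\pi$, and let $x\mapsto x'$ be the non-trivial automorphism of $L/k_\pi$. When applied to $3$-adic units, $\log$ denotes the $3$-adic logarithm.

We have $\Ok_\pi^\times=\mu_6\times(1+3\Ok_\pi)$, and $\log$ induces an isomorphism $\Ok_\pi^\times/\mu_6\cong3\Ok_\pi$. The unramified cubic extension of $k_\pi$ is generated by the cube roots of the elements of $1+3\pi\Ok_\pi$. Since $k_\pi(\zeta_9)=k_\pi(\sqrt[3]{\zeta})$, Kummer theory gives the following.

\begin{lemma} \label{lemma:local}
Let $x\in k_\pi^\times$. If $k_\pi(\zeta_9,\sqrt[3]{x})/k_\pi(\zeta_9)$ is unramified, then the valuation of $x$ in $k_\pi$ is divisible by $3$. If $x$ is a unit, then this extension is unramified if and only if $(\log x)^+\equiv0\pmod 9$, and it is trivial if and only if $\log x\in 9\Ok_\pi$. \qed
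\end{lemma}

\subsection{The anticyclotomic $\Z_p$-extension}
The field $k$ has class number one. By class field theory, the union of its ring class fields of $p$-power conductor has Galois group
\[ \mathcal{G}=\Ok_p^\times/\Z_p^\times\mu_3 \]
over $k$. We normalise this identification so that the Frobenius of a prime $(x)\nmid p$ is the class of $x$. Let $D$ be the torsion subgroup of $\mathcal{G}$. Its fixed field is the anticyclotomic $\Z_p$-extension $k_\infty=\bigcup_n k_n$.

Since $p$ is unramified in $k$, the map $a\mapsto a/\bar a$ identifies $\Ok_p^\times/\Z_p^\times$ with the group $\Ok_p^1$ of elements of norm one. It maps $1+p^j\Ok_p$ onto $\Ok_p^1\cap(1+p^j\Ok_p)$ for each $j\ge1$. The group $\Ok_p^1$ is the direct product of its torsion subgroup and $\Ok_p^1\cap(1+2p\Ok_p)\cong\Z_p$. With $m=m(n)$ as in \eqref{eq:m}, the group $D$ therefore embeds into $\mathcal{G}/(1+p^m\Ok_p)$, and the quotient is
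\[ G_n:=\Gal(k_n/k)\cong\Z/p^n\Z. \]
As $[\Q(\zeta_9):k]=3\ne p$, the fields $K_n=k_n(\zeta_9)$ are the layers of a $\Z_p$-extension of $K=\Q(\zeta_9)$, and we identify $\Gal(K_n/K)$ with $G_n$.

\begin{lemma} \label{lemma:anti}
The following statements hold.
\begin{itemize}
\item[(a)] The class of $\pi$ is an element of order two in $D$. In particular, the prime $(\pi)$ splits completely in $k_\infty$.
\item[(b)] The primes above $p$ are totally ramified in $k_\infty/k$.
\item[(c)] Let $\tau_1=1,\tau_2,\dots,\tau_r\in\Ok_p^\times$ represent the elements of $D/\langle\pi\rangle$. Then the $\tau_i$ are pairwise distinct modulo $k^\times\Q_p^\times$.
\item[(d)] If $1\le c\le n$ and $2c\le m$, then $j\mapsto 1+jp^{m-c}\zeta$ induces an isomorphism from $\Z/p^c\Z$ onto the subgroup of order $p^c$ of $G_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $\pi/\bar\pi=-1$. The extension $k_1/k$ is ramified at some prime above $p$. Since $k_1/\Q$ is normal, it is ramified at all of them, which gives (b). If $\tau=\tau_i/\tau_j$ lies in $k^\times\Q_p^\times$, then $\tau/\bar\tau$ is a root of unity in $k$. Hence it lies in $\mu_6$, which is the image of $\langle\pi\rangle\mu_3$, and so $i=j$. Finally, the map in (d) is a homomorphism because $2(m-c)\ge m$. For $a=1+jp^{m-c}\zeta$ we have $a/\bar a\equiv1+jp^{m-c}\pi \pmod{p^m}$ and $a/\bar a\in1+2p\Ok_p$, so it is injective.
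\end{proof}

We fix $\tau_1,\dots,\tau_r$ as in (c) for the rest of the article.

\subsection{New parts} \label{section:new}
For $n\ge1$ we put
\[ e_n=1-\frac1p\sum_{\sigma\in\Gal(k_n/k_{n-1})}\sigma,\qquad R_n=e_n\Z_3[G_n]. \]
Then $e_n$ is an idempotent, and $R_n$ is a product of unramified discrete valuation rings, of total rank $p^n-p^{n-1}$ over $\Z_3$. The ring homomorphisms $R_n\to\overline{\F}_3$ correspond to the faithful characters $G_n\to\overline{\F}_3^\times$. Since $p\ne3$, we have
\begin{equation} \label{eq:new}
Y(k_n)\cong Y(k_{n-1})\oplus e_nY(k_n),\qquad Y(K_n)\cong Y(K_{n-1})\oplus e_nY(K_n).
\end{equation}
Let $U_n$ be the group of units of $k_n$ modulo torsion, written additively, and let
\[ \mathcal{U}_n=e_n(U_n\otimes\Z_3)=e_n(\Ok_{k_n}^\times\otimes\Z_3). \]
The two expressions agree because $e_n$ annihilates $\mu_3$. By Dirichlet's theorem, $(U_n\otimes\Q)\oplus\Q$ is the regular representation of $G_n$. Hence $\mathcal{U}_n$ is free of rank one over $R_n$.

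\section{An elliptic curve with complex multiplication} \label{section:3}

Consider the family of elliptic curves
\[ E_s\colon y^2=x^3+sx^2-x,\qquad \omega_s=\frac{dx}{2y},\qquad \Delta(E_s,\omega_s)=16(s^2+4). \]
We let $(E,\omega)=(E_\pi,\omega_\pi)$. This curve is defined over $k$, and it has discriminant $16$ and $j$-invariant $0$. Thus it has good reduction at $\pi$ and complex multiplication by $\Ok$, which we normalise by $[a]^*\omega=a\omega$. We choose a uniformisation $E(\C)\cong\C/\Ok$ and use it to identify the Tate module $T=T_p(E)$ with $\Ok_p$. Let $V=T\otimes\Q_p$. By a \emph{lattice} in $V$ we mean a $\Z_p$-lattice.

\begin{def1}
For a lattice $M\supseteq T$, let $E_M$ be the quotient of $E$ by the finite subgroup $M/T$, and let $\omega_M$ be the differential on $E_M$ which pulls back to $\omega$. We put
\[ \delta(M)=\Delta(E_M,\omega_M)/\Delta(E,\omega)\in\overline{\Q}^\times. \]
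We extend $\delta$ to all lattices by means of the relation $\delta(p^{-1}M)=p^{12}\delta(M)$.
\end{def1}

We recall two standard facts. First, $\delta(M)$ is a unit outside of $p$ (see \cite[Chapter~12, \S2]{Lang}). Second, $\Gal(\overline{\Q}/k)$ acts on $T$ through a character $\rho$ with values in $\Ok_p^\times$, which sends the Frobenius of a prime $(x)\nmid2p$ to a generator of $(x)$ (see \cite[Chapter~II, \S9]{Sil}). Hence $\rho$ induces the natural projection onto $\mathcal{G}$. By the definition of $\delta$,
\begin{equation} \label{eq:galois}
\sigma\delta(M)=\delta(\rho(\sigma)M),\qquad \delta(\zeta M)=\delta(M).
\end{equation}

The reduction of $E$ at $\pi$ is the curve $\bar E\colon y^2=x^3-x$ over $\F_3$. It has four rational points, so the square of its Frobenius is $-3$. Thus $\bar E$ is supersingular, and all its endomorphisms are defined over $\F_9$. They form a maximal order $\OB$ in the quaternion algebra $B$ over $\Q$ which is ramified at $3$ and $\infty$. Reduction embeds $k$ into $B$ and identifies $T$ with $T_p(\bar E)$. In this way $B\otimes\Q_p=\End(V)$, and the reduced norm $\Nrd$ becomes the determinant.

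Let $\Pi\in\OB$ be the reduction of $[\pi]$. It is defined over $\F_3$ and has square $-3$, so it is the Frobenius up to sign. In particular, it anticommutes with the automorphism $\iota\colon(x,y)\mapsto(-x,iy)$. We identify $\Z_3[\iota]$ with $\Z_3[i]\subseteq L$. Then
\[ \OB_3:=\OB\otimes\Z_3=\Z_3[i]\oplus\Pi\,\Z_3[i],\qquad \Nrd(\alpha+\Pi\beta)=\alpha\alpha'+3\beta\beta'. \]

\begin{lemma} \label{lemma:lattices}
Let $M$ be a lattice in $V$.
\begin{itemize}
\item[(a)] We have $M=\gamma^{-1}T$ for some $\gamma\in\OB[1/p]^\times$. If $M\supseteq T$, then $\gamma\in\OB$.
\item[(b)] The number $\delta(M)$ lies in $L$, and $\delta(M)'=\delta(\pi M)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) we may assume that $M\supseteq T$. The quotient of $\bar E$ by $M/T$ is isomorphic to $\bar E$, since there is only one supersingular curve over $\overline{\F}_3$. For (b), note that the absolute Galois group of $k_\pi$ acts on $T$ through its unramified quotient, and that the Frobenius acts as $\pm\pi$. Since $\pi^2=-3$ preserves every lattice, the assertion follows from \eqref{eq:galois}.
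\end{proof}

We say that $M=\gamma^{-1}T$ has \emph{level} $m$ if $\Nrd(\gamma)=p^m$. Equivalently, $M=gT$ with $g\in\GL(V)$ and $v_p(\det g)=-m$. Let $x_m\in\GL(V)$ be given by $x_m(1)=p^{-m}$ and $x_m(\zeta)=\zeta$, and put
\[ T_m=x_mT=p^{-m}\Z_p+\Ok_p. \]
This lattice has level $m$, and it is stable under $1+p^m\Ok_p$.

\section{A class number formula} \label{section:4}

For $n\ge1$ and $m=m(n)$, we define
\[ \eta_n=\prod_{\tau\in D}\delta(\tau T_m). \]
By \eqref{eq:galois}, this is an element of $k_n$. It is a unit outside of $p$. By Lemma~\ref{lemma:anti}(b), the augmentation ideal of $\Z[G_n]$ maps $\eta_n$ into $U_n$. In particular, $e_n\eta_n$ is an element of $\mathcal{U}_n$.

The following proposition is a variant of the classical index formulas for elliptic units (see \cite{Ro73}). We include the proof because the exact power of $3$ matters.

\begin{prop} \label{prop:index}
For every $n\ge1$,
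\[ [\mathcal{U}_n:R_ne_n\eta_n]=|R_n/3R_n|\cdot|e_nY(k_n)|. \]
\end{prop}

\begin{proof}
Let $\chi$ be a faithful complex character of $G_n$. We view it as a character of $\mathcal{A}=(\Ok/p^m)^\times/(\Z/p^m)^\times$. It is non-trivial on $1+p^{m-1}\Ok$. For $a\in\mathcal{A}$ let $\Lambda_a=\Z a+p^m\Ok\subseteq\C$. Then $\delta(aT_m)=p^{12m}\Delta(\Lambda_a)/\Delta(\Ok)$. Kronecker's limit formula (see \cite[Chapter~20]{Lang}), transferred to $s=0$ by the functional equation, states that
\[ Z_a(s):=\sum_{0\ne x\in\Lambda_a}|x|^{-2s}=-1-\frac s6\log|\Delta(\Lambda_a)|+O(s^2). \]
Each element of $\Lambda_a$ is either prime to $p$ or divisible by $p$. If $x\in\Ok$ is prime to $p$, then $x\in\Lambda_a$ exactly when $a$ is the class of $x$. If $x\in p\Ok$, then the condition $x\in\Lambda_a$ depends only on $a$ modulo $p^{m-1}$. Therefore
\[ \sum_{a\in\mathcal{A}}\chi(a)Z_a(s)=\sum_{x\in\Ok,\ (x,p)=1}\chi(x)|x|^{-2s}=6L(s,\chi). \]
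We differentiate at $s=0$. The subgroup $\mu_3\subseteq\mathcal{A}$ has order three and does not change $\delta(aT_m)$, so we obtain
\begin{equation} \label{eq:kronecker}
\sum_{\sigma\in G_n}\chi(\sigma)\log|\sigma\eta_n|^2=-24\,L'(0,\chi).
\end{equation}

Now let $\theta=\sum_{j=1}^npe_j\eta_j\in U_n$. If $\chi$ is a character of $G_n$ of order $p^j>1$, then \eqref{eq:kronecker} for the layer $k_j$ gives
\[ \sum_{\sigma\in G_n}\chi(\sigma)\log|\sigma\theta|^2=-24\,p^{n-j+1}L'(0,\chi). \]
By the group determinant formula (see \cite[Lemma~5.26]{Wa97}), the regulator of $\Z[G_n]\theta$ is the absolute value of $24^{p^n-1}\prod_{\chi\ne1}L'(0,\chi)$, up to a power of $p$. By the analytic class number formula, $\prod_{\chi\ne1}L'(0,\chi)=6\,h(k_n)\mathrm{Reg}(k_n)/w$, where $w$ is the number of roots of unity in $k_n$. Since $v_3(w)=1$, it follows that
\[ v_3\bigl([U_n:\Z[G_n]\theta]\bigr)=p^n-1+v_3(h(k_n)). \]
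We have $U_n\otimes\Z_3=\bigoplus_{j=1}^n\mathcal{U}_j$ and $\Z_3[G_n]\theta=\bigoplus_{j=1}^nR_je_j\eta_j$. Subtracting the formula for $n-1$ from that for $n$, and using \eqref{eq:new}, we obtain the proposition.
\end{proof}

\section{Auxiliary results} \label{section:5}

For a lattice $M$ we put
\[ f(M)=\log\bigl(\delta(M)\delta(\pi M)\bigr)=\mathrm{Tr}_{L/k_\pi}\log\delta(M)\in k_\pi, \]
where the second equality is Lemma~\ref{lemma:lattices}(b). In this section we compute $f(M)$ modulo~$27$.

\subsection{Periods}
A direct calculation shows that
\[ \Bigl((s^2+4)\frac{\partial^2}{\partial s^2}+2s\frac{\partial}{\partial s}+\frac14\Bigr)\omega_s=-\frac14\,d\Bigl(\frac{x^2(x^2+1)}{y^3}\Bigr). \]
The operator on the left is therefore the Picard--Fuchs operator of $\omega_s$. Writing $(a)_j=a(a+1)\cdots(a+j-1)$, its even and odd solutions at $s=0$ are
\[ F_0(s)=\sum_{j\ge0}\frac{(1/4)_j^2}{(1/2)_j\,j!}\Bigl(-\frac{s^2}4\Bigr)^j,\qquad F_1(s)=s\sum_{j\ge0}\frac{(3/4)_j^2}{(3/2)_j\,j!}\Bigl(-\frac{s^2}4\Bigr)^j. \]
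Let $\Z_3\langle X\rangle$ be the ring of power series over $\Z_3$ whose coefficients tend to zero.

\begin{lemma} \label{lemma:series}
There are $H_0,H_1\in1+3\Z_3\langle X\rangle$ such that
\[ F_0(\pi t)=H_0(t^2),\qquad F_1(\pi t)=\pi t\,H_1(t^2). \]
\end{lemma}

\begin{proof}
These equations define $H_0,H_1\in1+X\Q[[X]]$. The coefficients of $X$ are $3/32$ and $9/32$. We have $(a)_j/j!\in\Z_3$ for each $a\in\Z_3$, and
\[ \frac{(1/2)_j}{j!}=4^{-j}\binom{2j}{j},\qquad\frac{(3/2)_j}{j!}=4^{-j}(2j+1)\binom{2j}{j}. \]
The integer $(2j+1)\binom{2j}j$ divides $\mathrm{lcm}(1,\dots,2j+1)$. Hence the coefficients of $X^j$ in $H_0$ and $H_1$ have valuation at least $j-\lfloor\log_3(2j+1)\rfloor$, with the real logarithm to base $3$. This bound is positive for $j\ge2$ and tends to infinity.
\end{proof}

Let $\mathbb{H}=H^1_{\mathrm{cris}}(\bar E_{\F_9}/\Z_3[i])\otimes L$. The ring $\OB_3$ acts $L$-linearly on $\mathbb{H}$ by pullback. For $s\in\pi\Ok_L$, the curve $E_s$ lifts $\bar E$, and we use the comparison theorem of Berthelot and Ogus (see \cite[\S2]{BO} and \cite{Og}) in the following form. There is a canonical isomorphism $H^1_{\mathrm{dR}}(E_s/L)\cong\mathbb{H}$. Under these isomorphisms, pullback by a homomorphism between two lifts becomes pullback by its reduction, and the elements of $\mathbb{H}$ become the horizontal sections of the Gauss--Manin connection on the residue disc of $s=0$.

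Let $[\omega_s]\in\mathbb{H}$ be the class of $\omega_s$. As a function of $s$, it satisfies the Picard--Fuchs equation. Hence there are $b_0,b_1\in\mathbb{H}$ such that
\begin{equation} \label{eq:omega}
[\omega_s]=F_0(s)b_0+F_1(s)b_1\qquad\text{for all }s\in\pi\Ok_L.
\end{equation}

\begin{lemma} \label{lemma:action}
The vectors $w_0=F_0(\pi)b_0$ and $w_1=F_1(\pi)b_1$ form a basis of $\mathbb{H}$. For $\alpha,\beta\in\Z_3[i]$ and $\xi=\alpha+\pi\beta\in L$, we have
\[ (\alpha+\Pi\beta)^*[\omega]=\xi w_0+\xi'w_1. \]
\end{lemma}

\begin{proof}
The formula $(x,y)\mapsto(-x,iy)$ defines an isomorphism $E_s\to E_{-s}$ which lifts $\iota$ and pulls $\omega_{-s}$ back to $i\omega_s$. Since $F_0$ is even and $F_1$ is odd, \eqref{eq:omega} gives $\iota^*w_0=iw_0$ and $\iota^*w_1=-iw_1$. Moreover, $[\omega]=w_0+w_1$ is non-zero, and $\Pi^*[\omega]=\pi[\omega]$. As $\Pi^*$ interchanges the two eigenspaces of $\iota^*$, we obtain $\Pi^*w_0=\pi w_1$ and $\Pi^*w_1=\pi w_0$. Thus $w_0$ and $w_1$ are both non-zero, and they form a basis. Finally, $\alpha^*[\omega]=\alpha w_0+\alpha'w_1$ and $(\Pi\beta)^*[\omega]=\beta^*\Pi^*[\omega]=\pi(\beta w_0+\beta'w_1)$.
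\end{proof}

\subsection{Logarithms of elliptic units}

\begin{def1} \label{def:Phi}
Let $\gamma\in\OB_3^\times$, and write $\gamma^{-1}=\alpha+\Pi\beta$ with $\alpha\in\Z_3[i]^\times$ and $\beta\in\Z_3[i]$. Let $\eps=\eps(\gamma)\in\{\pm1\}$ be congruent to $\Nrd(\gamma)$ modulo $3$. We put $\xi=\alpha+\pi\beta$, $Z=(\xi'/\xi)^2$ and
\[ \Phi(\gamma)=-\frac43\log(\xi\xi')-\frac{Z+Z^{-1}-2\eps}{3}\ \in\ \Ok_\pi/3\Ok_\pi. \]
\end{def1}

Let us check that this makes sense. We have $\log(\xi\xi')\in3\Ok_\pi$ and $Z'=Z^{-1}$. In the residue field $\F_9$ we have $\alpha'=\alpha^3$, so that $Z\equiv\alpha^4\equiv\alpha\alpha'\equiv\eps\pmod\pi$. Hence
\begin{equation} \label{eq:traceZ}
Z^j+Z^{-j}-2\eps^j=(Z^j-\eps^j)^2/Z^j\in3\Ok_\pi\qquad\text{for all }j\ge0.
\end{equation}
Note also that $\Phi(\gamma)$ depends only on the class of $\gamma$ modulo $9\OB_3$.

\begin{prop} \label{prop:congruence}
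There are constants $\kappa_{1},\kappa_{-1}\in\Z_3$ such that
\[ f(\gamma^{-1}T)\equiv9\Phi(\gamma)+\kappa_{\eps(\gamma)}\pmod{27\Ok_\pi} \]
for every $\gamma\in\OB[1/p]^\times$.
\end{prop}

\begin{proof}
Replacing $\gamma$ by $p\gamma$ adds $24\log p$ to both sides. We may therefore assume that $\gamma\in\OB$. Let $M=\gamma^{-1}T$. The subgroup $M/T$ is defined over $L$ and has order prime to $3$. Hence $E_M$ has good reduction over $\Ok_L$, and $\gamma$ identifies its reduction with $\bar E$ over $\F_9$.

Choose a Weierstrass equation $y^2=x^3+a_2x^2+a_4x+a_6$ for $E_M$ whose coordinates reduce to those of $\bar E$ under this identification. By Hensel's lemma, a translation and a scaling which are trivial modulo $\pi$ achieve $a_6=0$ and $a_4=-1$. We thus obtain $t\in\Ok_L$ and an isogeny
\[ \psi\colon E\longrightarrow E_{\pi t} \]
with kernel $M/T$ and reduction $\gamma$. Write $\psi^*\omega_{\pi t}=c\,\omega$. Then $\omega_M=c^{-1}\omega_{\pi t}$, and therefore
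\begin{equation} \label{eq:delta}
\delta(M)=c^{12}(4-3t^2).
\end{equation}

In $\mathbb{H}$ we have $[\omega_{\pi t}]=c\,(\gamma^{-1})^*[\omega]$. By \eqref{eq:omega} and Lemmas~\ref{lemma:series} and~\ref{lemma:action}, this means that
\[ c\,\xi=\frac{H_0(t^2)}{H_0(1)},\qquad c\,\xi'=t\,\frac{H_1(t^2)}{H_1(1)}. \]
Dividing these equations, we see first that $t\equiv\xi'/\xi\pmod3$, so that $t^2\equiv Z\pmod3$. Since $1+3\Z_3\langle X\rangle$ is a group, we then obtain polynomials $P_1,P_2\in\Z_3[X]$, independent of $\gamma$, such that
\[ c\,\xi\equiv1+3P_1(Z),\qquad t^2\equiv Z+3P_2(Z)\pmod{9\Ok_L}. \]
The first congruence gives $12\log c\equiv-12\log\xi+36P_1(Z)\pmod{27}$. For $u=1-t^2$ we have
\[ \log(4-3t^2)=\log(1+3u)\equiv3u-\tfrac92u^2+9u^3\pmod{27}. \]
Inserting the second congruence and using \eqref{eq:delta}, we find that
\[ \log\delta(M)\equiv-12\log\xi+3(1-Z)+9P(Z)\pmod{27\Ok_L} \]
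for a polynomial $P\in\Z_3[X]$ which does not depend on $\gamma$. Now we take the trace to $k_\pi$. By \eqref{eq:traceZ}, the trace of $P(Z)$ is congruent to $2P(\eps)$ modulo $3$. Hence
\[ f(M)\equiv-12\log(\xi\xi')-3(Z+Z^{-1})+6+18P(\eps)\pmod{27\Ok_\pi}. \]
This is the assertion, with $\kappa_\eps=6-6\eps+18P(\eps)$.
\end{proof}

The proposition shows that, for $\gamma\in\OB[1/p]^\times$, the value $\Phi(\gamma)$ depends only on the lattice $M=\gamma^{-1}T$. We denote it by
\[ \Phi(M)=\Phi^+(M)+\Phi^-(M)\pi,\qquad \Phi^\pm(M)\in\F_3. \]
As $\Phi(\gamma)$ depends only on $\gamma$ modulo $9$, this function on lattices is invariant under
\[ \Gamma=\{h\in\OB[1/p]^\times: h\equiv1\bmod9\OB_3\}. \]
The next lemma is the source of the alternation in Theorem~\ref{thm:A}.

\begin{lemma} \label{lemma:Phi}
Let $m$ be an integer. On the set of lattices of level $m$,
\begin{itemize}
\item[(a)] the function $\Phi^+$ is constant if and only if $p^m\equiv2\pmod3$;
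\item[(b)] the function $\Phi^-$ is not constant.
\end{itemize}
\end{lemma}

\begin{proof}
Since $B$ is split at $p$, strong approximation (see \cite[Th\'eor\`eme~III.4.3]{Vig}) shows that the elements of reduced norm one in $\OB[1/p]$ are dense in those of $\OB_3$. The values of $\Phi$ on the lattices of level $m$ are therefore exactly its values on the set $\{\gamma\in\OB_3^\times:\Nrd(\gamma)=p^m\}$. Let $\gamma$ belong to this set. We use the notation of Definition~\ref{def:Phi}, and we write
\[ \beta/\alpha=x+iy,\qquad q=x^2+y^2,\qquad x,y\in\Z_3. \]
Then $p^{-m}=\alpha\alpha'(1+3q)$. Every pair $(x,y)$ occurs, because the norm map $\Z_3[i]^\times\to\Z_3^\times$ is surjective.

(a) We have $\xi\xi'=\alpha\alpha'(1-3q+2x\pi)$. Its norm to $\Q_3$ is
\[ (\alpha\alpha')^2\bigl((1-3q)^2+12x^2\bigr)=(\alpha\alpha')^2\bigl((1+3q)^2-12y^2\bigr)\equiv p^{-2m}(1-12y^2)\pmod9. \]
Since $(\log\xi\xi')^+$ is half of the logarithm of this norm,
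\[ (\log\xi\xi')^+\equiv-m\log p-6y^2\pmod9. \]
Next, $(\alpha'/\alpha)^2$ lies in $\Z_3[i]$, so it is congruent to $\eps$ modulo $3$. Hence
\[ Z=\Bigl(\frac{\alpha'}{\alpha}\Bigr)^2\Bigl(\frac{1+\pi(x-iy)}{1+\pi(x+iy)}\Bigr)^2\equiv\eps(1-4i\pi y)\pmod3, \]
and therefore
\[ Z+Z^{-1}-2\eps=(Z-\eps)^2/Z\equiv48\eps y^2\equiv3\eps y^2\pmod{3\pi}. \]
Combining the two computations, we obtain
\begin{equation} \label{eq:Phi+}
\Phi^+(\gamma)\equiv\frac{4m\log p}{3}+8y^2-\eps y^2\equiv\frac{m\log p}{3}-(1+\eps)y^2\pmod3.
\end{equation}
This is independent of $y$ if and only if $\eps=-1$.

(b) The element $u=\exp(3\Pi)\in\Z_3[\Pi]^\times$ has reduced norm one. If we replace $\gamma^{-1}$ by $u\gamma^{-1}$, then both $\xi$ and $\xi'$ are multiplied by $\exp(3\pi)$. Thus $Z$ is unchanged, and $\Phi(\gamma)$ changes by $-8\pi$. So $\Phi^-(\gamma)$ changes by $1$.
\end{proof}

\begin{example}
Let $p=2$, and let $M/T$ be cyclic of order $4$. For every lattice $N$, the product of the values of $\delta$ on the three lattices which contain $N$ with index two is $\pm2^{12}\delta(N)^3$. Applying this twice gives $\delta(M)\delta(\pi M)=\pm2^{12}$. Hence
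\[ f(M)-f(\tfrac12T)=-12\log2\equiv9\pmod{27}. \]
This agrees with Proposition~\ref{prop:congruence} and \eqref{eq:Phi+}. Indeed, both lattices have level $2$, and one finds $y^2\equiv1\pmod 3$ for $M$ and $y=0$ for $\frac12T$.
\end{example}

\section{Non-vanishing theorems} \label{section:6}

We use the following special case of a theorem of Cornut and Vatsal. Recall the elements $\tau_1,\dots,\tau_r$ from Lemma~\ref{lemma:anti}.

\begin{thm}[Cornut--Vatsal] \label{thm:CV}
Let $J\subseteq\GL(V)$ be a compact open subgroup. The following holds for all sufficiently large $m$. Let $a_0\in\Ok_p^\times$ and $g_1,\dots,g_r\in\GL(V)$ satisfy $\det g_i=\det(\tau_ia_0x_m)$ for all $i$. Then there is an $a\in\Ok_p^\times$ such that
\[ \tau_iax_m\in\Gamma g_iJ\qquad\text{for }i=1,\dots,r. \]
\end{thm}

\begin{proof}
We deduce this from \cite[Corollary~2.10]{CV}, applied to the definite algebra $B$ over $\Q$, the subfield $k$ and the prime $p$. A hat denotes finite ad\`eles. Let $H\subseteq\widehat B^\times$ be a compact open subgroup, and let $\mathcal{C}$ be an open subgroup of $k^\times\backslash\widehat k^\times$. The cited result applies to elements $\tau_i\in\widehat k^\times$ whose $p$-components are pairwise distinct modulo $k^\times\Q_p^\times$. It says that, for all but finitely many points $x$ in the image of $(B\otimes\Q_p)^\times$ in $k^\times\backslash\widehat B^\times/H$, the set
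\[ \{(B^\times\tau_iaxH)_{1\le i\le r}:a\in\mathcal{C}\} \]
is a union of fibres of the reduced norm map
\[ (B^\times\backslash\widehat B^\times/H)^r\longrightarrow(\Q_{>0}\backslash\widehat\Q^\times/\Nrd(H))^r. \]

Our $\tau_i$ satisfy the hypothesis by Lemma~\ref{lemma:anti}(c). We take
\[ H=J\times(1+9\OB_3)\times\prod_{v\ne3,p}(\OB\otimes\Z_v)^\times, \]
and we let $\mathcal{C}$ be the image of $\Ok_p^\times\cdot(\widehat k^\times\cap H)$. The points $x_m$ are pairwise distinct, because the ring of multipliers of $T_m$ in $k\otimes\Q_p$ is $\Z_p+p^m\Ok_p$. For large $m$ we therefore find $a\in\Ok_p^\times$ with $\tau_iax_m\in b_ig_iH$ for certain $b_i\in B^\times$. The components away from $p$ show that $b_i\in\Gamma$.
\end{proof}

Let $\F=\F_3(\mu_{2p})$, and let $p^c$ be the number of $p$-power roots of unity in $\F$. For $j\in\Z$, let $u_j\in\GL(V)$ be the unipotent element given by
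\[ u_j(1)=1+jp^{-c}\zeta,\qquad u_j(\zeta)=\zeta. \]
The lattice $u_jT$ depends only on $j$ modulo $p^c$. For $m>c$ we have
\begin{equation} \label{eq:unipotent}
(1+jp^{m-c}\zeta)T_m=\Z_p(p^{-m}+jp^{-c}\zeta)+\Ok_p=x_mu_jT.
\end{equation}

\begin{lemma} \label{lemma:W}
Let $\phi$ be an $\F_3$-valued function on the lattices in $V$ which is not constant on the lattices of level $m$. Let $\vartheta\in\F$ be a primitive $p^c$-th root of unity, and put
\[ W(g)=\sum_{j\bmod p^c}\vartheta^j\phi(gu_jT),\qquad g\in\GL(V). \]
Then $W(g)\ne0$ for some $g$ with $v_p(\det g)=-m$.
\end{lemma}

\begin{proof}
Suppose that $W(g)=0$ for all such $g$. For $b\in\Z$ prime to $p$, let $d_b\in\GL(T)$ fix $1$ and send $\zeta$ to $b\zeta$. Then $d_bu_jT=u_{bj}T$. The equations $W(gd_b)=0$ thus show that the function $j\mapsto\phi(gu_jT)$ on $\Z/p^c\Z$ is orthogonal to every faithful character. Since $p\ne3$, Fourier inversion implies that this function has period $p^{c-1}$. Therefore
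\[ \phi(gT)=\phi(gu_{p^{c-1}}T)\qquad\text{whenever }v_p(\det g)=-m. \]
The lattices of level $m$ correspond bijectively to the vertices of one parity in the Bruhat--Tits tree. The vertices $T$ and $u_{p^{c-1}}T$ have distance two, and $\GL(T)$ acts transitively on the vertices at distance two from $T$. So $\phi$ takes the same value on any two lattices of level $m$ at distance two. It is therefore constant on the lattices of level $m$, which is a contradiction.
\end{proof}

Now let $n\ge1$ and $m=m(n)$. For $a\in\Ok_p^\times$ we put
\[ \Psi_n(a)=\sum_{i=1}^r\Phi(\tau_iaT_m)\in\Ok_\pi/3\Ok_\pi. \]
Let $\sigma\in G_n$ be the image of $a$, and let $\eps\in\{\pm1\}$ be congruent to $p^m$ modulo $3$. By \eqref{eq:galois} and Proposition~\ref{prop:congruence},
\begin{equation} \label{eq:logeta}
\log(\sigma\eta_n)=\sum_{i=1}^rf(\tau_iaT_m)\equiv9\Psi_n(a)+r\kappa_\eps\pmod{27\Ok_\pi}.
\end{equation}
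In particular, $\Psi_n$ is a function on $G_n$. We define
\[ \Theta_n^\pm=e_n\sum_{\sigma\in G_n}\Psi_n^\pm(\sigma)\,\sigma^{-1}\in R_n/3R_n. \]

\begin{thm} \label{thm:Theta}
For all sufficiently large $n$, the following statements hold.
\begin{itemize}
\item[(a)] If $p^m\equiv2\pmod3$, then $\Theta_n^+=0$.
\item[(b)] If $p^m\equiv1\pmod3$, then $\Theta_n^+$ is a unit in $R_n/3R_n$.
\item[(c)] $\Theta_n^-$ is a unit in $R_n/3R_n$.
\end{itemize}
\end{thm}

\begin{proof}
In case (a), the function $\Psi_n^+$ is constant by Lemma~\ref{lemma:Phi}, and $e_n$ annihilates the sum of the elements of $G_n$.

We prove (b) and (c) together. Let $\bullet$ be the sign in question. By Lemma~\ref{lemma:Phi}, the function $\phi=\Phi^\bullet$ is not constant on the lattices of level $m$. Put
\[ J=\bigcap_{j\bmod p^c}u_j\GL(T)u_j^{-1}. \]
This group does not depend on $n$. We take $n$ so large that $n\ge c$, that $m\ge2c$, and that Theorem~\ref{thm:CV} applies to $J$ and $m$.

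Suppose that $\Theta_n^\bullet$ is not a unit. Then there is a faithful character $\chi\colon G_n\to\overline{\F}_3^\times$ such that
\[ \sum_{\sigma\in G_n}\chi(\sigma)\Psi_n^\bullet(a\sigma)=0\qquad\text{for all }a\in\Ok_p^\times. \]
The extension $\F(\mu_{p^n})/\F$ has degree $p^{n-c}$. The trace of a root of unity $\varrho\in\mu_{p^n}$ is $p^{n-c}\varrho$ if $\varrho\in\mu_{p^c}$, and it is zero otherwise. Since $\Psi_n^\bullet$ takes values in $\F_3$, taking traces shows that the above sum still vanishes if $\sigma$ runs only over the subgroup of order $p^c$. By Lemma~\ref{lemma:anti}(d) and \eqref{eq:unipotent}, this means that
\begin{equation} \label{eq:relation}
\sum_{i=1}^rW(\tau_iax_m)=0\qquad\text{for all }a\in\Ok_p^\times.
\end{equation}
Here $W$ is the function of Lemma~\ref{lemma:W} for $\vartheta=\chi(1+p^{m-c}\zeta)$. It is left invariant under $\Gamma$ and right invariant under $J$, and it satisfies $W(gu_1)=\vartheta^{-1}W(g)$.

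By Lemma~\ref{lemma:W}, there is a $g$ with $v_p(\det g)=-m$ and $W(g)\ne0$. Since the norm map $\Ok_p^\times\to\Z_p^\times$ is surjective, we can choose $a_0\in\Ok_p^\times$ with $\det(a_0x_m)=\det g$. We apply Theorem~\ref{thm:CV} twice, first with $g_1=g$ and then with $g_1=gu_1$, and both times with $g_i=\tau_ia_0x_m$ for $i\ge2$. In view of \eqref{eq:relation}, we obtain
\[ W(g)+\sum_{i=2}^rW(g_i)=0=\vartheta^{-1}W(g)+\sum_{i=2}^rW(g_i). \]
As $\vartheta\ne1$, this contradicts $W(g)\ne0$.
\end{proof}

\section{Main theorems} \label{section:7}

In this section $n$ is large enough for Theorem~\ref{thm:Theta} to hold, and $m=m(n)$.

\subsection{The fields $k_n$}
By Lemma~\ref{lemma:anti}(a), our fixed embedding maps $k_n$ into $k_\pi$. Composing it with the elements of $G_n$, we obtain the completions of $k_n$ at all the primes above $3$. Since logarithms of units of $k_\pi$ lie in $3\Ok_\pi$, we have two $R_n$-linear maps
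\[ \mathcal{L}^\pm\colon\mathcal{U}_n\longrightarrow R_n,\qquad\mathcal{L}^\pm(u)=\frac13\sum_{\sigma\in G_n}(\log\sigma u)^\pm\,\sigma^{-1}. \]

\begin{thm} \label{thm:kn}
We have $e_nY(k_n)=0$. Moreover, $\mathcal{U}_n$ has a generator $u$ over $R_n$ such that $\mathcal{L}^\pm(u)\equiv\Theta_n^\pm\pmod3$ for both signs.
\end{thm}

\begin{proof}
Let $u$ be any generator, and write $e_n\eta_n=bu$ with $b\in R_n$. The constant $r\kappa_\eps$ in \eqref{eq:logeta} disappears when we apply $e_n$. Hence
\begin{equation} \label{eq:bL}
b\,\mathcal{L}^\pm(u)\equiv3\Theta_n^\pm\pmod{9R_n}.
\end{equation}
Since $\Theta_n^-$ is a unit, it follows that $b$ divides $3$ in $R_n$. On the other hand, Proposition~\ref{prop:index} says that
\[ |R_n/bR_n|=|R_n/3R_n|\cdot|e_nY(k_n)|. \]
Therefore $e_nY(k_n)=0$ and $b\in3R_n^\times$. After changing the generator $u$ we may assume that $b=3$, and then \eqref{eq:bL} gives the second assertion.
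\end{proof}

\subsection{The fields $K_n$}

\begin{thm} \label{thm:Kn}
We have $e_nY'(K_n)=0$ and
\[ e_nY(K_n)\cong\begin{cases}0&\text{if }p^m\equiv1\pmod3,\\(\Z/3\Z)^{p^n-p^{n-1}}&\text{if }p^m\equiv2\pmod3.\end{cases} \]
\end{thm}

\begin{proof}
Let $C=\Gal(K_n/k_n)\cong\Z/3\Z$, and let $N$ be the maximal unramified $3$-extension of $K_n$ which is abelian over $k_n$. Since $C$ is cyclic, class field theory gives an exact sequence of $G_n$-modules
\[ 0\longrightarrow Y(K_n)_C\longrightarrow\Gal(N/k_n)\longrightarrow C\longrightarrow0. \]
The group $G_n$ acts trivially on $C$, so $e_nY(K_n)_C=e_n\Gal(N/k_n)$. It also acts trivially on $\mu_3$, and $e_n$ is invariant under $\sigma\mapsto\sigma^{-1}$. By Kummer theory, $e_nY(K_n)_C\otimes\F_3$ is therefore dual to
\[ S=\{x\in e_n(k_n^\times\otimes\F_3): K_n(\sqrt[3]{x})/K_n\text{ is unramified}\}. \]
In the same way, $e_nY'(K_n)_C\otimes\F_3$ is dual to the subgroup $S'\subseteq S$ of those $x$ for which the primes above $3$ split completely in $K_n(\sqrt[3]{x})/K_n$.

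Let $x\in S$. The valuations of $x$ at the primes outside of $3$ are divisible by $3$, because these primes are unramified in $K_n/k_n$. By Lemma~\ref{lemma:local}, the same holds at the primes above $3$. Since $e_nY(k_n)=0$, it follows that $x\in\mathcal{U}_n/3\mathcal{U}_n$. Conversely, cube roots of units generate extensions which are unramified outside of $3$. Applying Lemma~\ref{lemma:local} at every prime above $3$, we obtain
\begin{align*}
S&=\{x\in\mathcal{U}_n/3\mathcal{U}_n:\mathcal{L}^+(x)\equiv0\bmod3\},\\
S'&=\{x\in\mathcal{U}_n/3\mathcal{U}_n:\mathcal{L}^+(x)\equiv\mathcal{L}^-(x)\equiv0\bmod3\}.
\end{align*}
Theorems~\ref{thm:kn} and~\ref{thm:Theta} now show that $S'=0$, that $S=0$ if $p^m\equiv1\pmod3$, and that $S\cong R_n/3R_n$ if $p^m\equiv2\pmod3$.

Since $S'=0$, Nakayama's lemma gives $e_nY'(K_n)=0$. Hence $e_nY(K_n)$ is contained in the subgroup of the class group generated by the primes above $3$. These primes are totally ramified in $K_n/k_n$, so $C$ acts trivially on $e_nY(K_n)$. Multiplication by $3$ on $e_nY(K_n)$ thus agrees with the norm element of $C$, which factors through $e_nY(k_n)=0$. We conclude that
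\[ e_nY(K_n)=e_nY(K_n)_C\otimes\F_3 \]
is dual to $S$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Combine Theorems~\ref{thm:kn} and~\ref{thm:Kn} with \eqref{eq:new}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since $p\equiv2\pmod3$, we have $p^{m(n)}\equiv2\pmod3$ if and only if $m(n)$ is odd. By \eqref{eq:m}, this means that $n$ is even if $p$ is odd, and that $n$ is odd if $p=2$. By Theorem~\ref{thm:B}, there is an integer $\nu$ such that
\[ v_3(h_n)=\nu+\sum_{\substack{1\le j\le n\\ m(j)\text{ odd}}}(p^j-p^{j-1}) \]
for all large $n$. Summing the geometric series gives the stated formulas. Thus $v_3(h_n)/p^n$ tends to $p/(p+1)$ along one parity of $n$, and to $1/(p+1)$ along the other. Conjecture~\ref{conj} would imply that this sequence converges to $\beta$.
\end{proof}

\begin{rem}
The groups in Theorem~\ref{thm:Kn} are elementary abelian. The formulas of Theorem~\ref{thm:A} therefore also hold, with a possibly different constant $\nu$, for the $3$-ranks of the class groups of the $K_n$. So the analogue of Conjecture~\ref{conj} for $\ell$-ranks is false as well.
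\end{rem}

\begin{rem}
Since we use Theorem~\ref{thm:CV}, we obtain no explicit bound for the layer from which the formulas hold, and we do not determine $\nu$. We make no claim about Conjecture~\ref{conj} for cyclotomic $\Z_p$-extensions. No finite prime splits completely in such an extension, so the mechanism used here is not available.
\end{rem}

\end{document}
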